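\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sF}{\mathsf{F}}

\title[Strong cosmic censorship]
{Spectral gap and failure of strong cosmic censorship
for near extremal Reissner--Nordstr\"om--de Sitter black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the spectral gap of the wave equation on a
Reissner--Nordstr\"om--de Sitter black hole is at least $1-o(1)$ times
the surface gravity of the Cauchy horizon, as the black hole approaches
extremality. No symmetry is imposed on the waves. For the spherically
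symmetric Einstein--Maxwell--scalar field system with positive
cosmological constant, we obtain open sets of smooth Cauchy data whose
maximal developments extend with a $W^{1,p}_{loc}$ metric, for any
prescribed $p<\infty$. Thus Christodoulou's formulation of strong cosmic
censorship is false for this model.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\emph{Strong cosmic censorship} is the conjecture that the maximal
globally hyperbolic development of generic data for the Einstein
equations cannot be extended. Its content depends on the regularity
required of the extension. The formulation of Christodoulou \cite{Chr}
forbids continuous extensions with locally square integrable Christoffel
symbols, which is the natural class for weak solutions.

The standard testing ground is the Einstein--Maxwell--scalar field system
\begin{equation}\label{eq:EMS}
\begin{gathered}
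  R_{\mu\nu}=\Lambda g_{\mu\nu}+2\partial_\mu\phi\,\partial_\nu\phi
  +2\mathcal F_{\mu\alpha}\mathcal F_\nu{}^{\alpha}
  -\tfrac12 g_{\mu\nu}\mathcal F_{\alpha\beta}\mathcal F^{\alpha\beta},\\
  \square_g\phi=0,\qquad d\mathcal F=d{*}\mathcal F=0,
\end{gathered}
\end{equation}
with $\phi$ real valued. When $\Lambda=0$ and the data are spherically
symmetric and two ended, the picture is well understood. The metric
extends continuously across a Cauchy horizon \cite{Daf03}, \cite{Daf14},
but generically it has no $C^2$ extension \cite{LO}. The reason is that
waves decay only polynomially outside the black hole, while they are
amplified exponentially inside.

When $\Lambda>0$ the decay is exponential too, and the answer depends on a
comparison of rates. The reference solution is the
Reissner--Nordstr\"om--de Sitter metric
\begin{equation}\label{eq:RNdS}
  g=-F\,dt^2+F^{-1}dr^2+r^2d\omega^2_{\mathbb S^2},\qquad
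  F=1-\frac{2M}{r}+\frac{Q^2}{r^2}-\frac{\Lambda r^2}{3}.
\end{equation}
We assume that $F$ has three positive roots $r_-<r_+<r_c$, the radii of the
Cauchy, event and cosmological horizons, and we use them as parameters.
The surface gravities $\kappa_-,\kappa_+,\kappa_c$ are the values of
$\frac12|dF/dr|$ at the roots. The \emph{extremal limit} is $r_-\to r_+$;
in this limit $\kappa_\pm\to0$ and $\kappa_-/\kappa_+\to1$.

\begin{definition}[Spectral gap]\label{def:gap}
Let $dx=dr/F$, and let $t_*-t$ be a smooth function of $r\in(r_+,r_c)$,
equal to $x$ near $r_+$ and to $-x$ near $r_c$. A number
$\sigma\in\mathbb C$ is a \emph{quasinormal frequency} if $\square_g\phi=0$
has a nonzero solution $e^{-i\sigma t_*}f$ with
$f\in C^\infty([r_+,r_c]\times\mathbb S^2)$. The \emph{spectral gap}
$\alpha$ is the infimum of $-\Im\sigma$ over the nonzero quasinormal
frequencies, and we set $\beta=\alpha/\kappa_-$.
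\end{definition}

Hintz and Vasy \cite{HV} showed that smooth linear waves have regularity
$H^{\frac12+\beta-0}$ at the Cauchy horizon; see also \cite{CF}. Thus
$\beta>\frac12$ is the condition for a violation of the conjecture at the
linear level. It was long believed that this never happens \cite{BMM},
until the computations of Cardoso, Costa, Destounis, Hintz and Jansen
\cite{CCDHJ} indicated that $\beta\to1$ in the extremal limit.
Frequencies of size $O(\kappa_+)$ were then studied rigorously in \cite{Joy},
and located by Hintz \cite{Hin}. This does not give a lower bound for $\beta$,
since one must also exclude frequencies with $|\Re\sigma|\gg\kappa_+$,
uniformly in the angular momentum.

For the nonlinear problem in spherical symmetry, Costa, Gir\~ao, Nat\'ario
and Silva \cite{CGNS} constructed extensions with square integrable
Christoffel symbols, \emph{assuming} a fast enough exponential decay along
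the event horizon; see \cite{Ros} for charged fields and \cite{Luna} for
numerical evidence. To our knowledge, neither the inequality
$\beta>\frac12$ nor the required nonlinear decay has been proved for any
value of the parameters.

We settle both questions near extremality. The first result concerns
linear waves without symmetry.

\begin{theorem}[Spectral gap]\label{the:gap}
Let $0<r_+<r_c$ and $0<\epsilon<1$. If $r_+-r_-$ is sufficiently small,
the only quasinormal frequency with
$\Im\sigma\ge-(1-\epsilon)\kappa_+$ is $\sigma=0$. In particular
$\liminf_{r_-\to r_+}\beta\ge1$.
\end{theorem}

In the next statement $\Sigma\simeq\mathbb R\times\mathbb S^2$ is the time
symmetric slice of the maximal extension of \eqref{eq:RNdS}. Cauchy data
are understood to satisfy the constraint equations.

\begin{theorem}[Failure of strong cosmic censorship]\label{the:scc}
Let $0<r_+<r_c<e^{\pi/2}r_+$ and $2\le p<\infty$, and let $r_+-r_-$ be
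sufficiently small. Then there are a compact set $\Sigma_0\subset\Sigma$ and
$\delta_0>0$ with the following property. Take any smooth, spherically
symmetric Cauchy data for \eqref{eq:EMS} on $\Sigma$ which are
$\delta_0$-close in $C^1(\Sigma_0)$ to the data of \eqref{eq:RNdS}, $\phi=0$.
Then the maximal globally hyperbolic development has a Cauchy horizon
across which $g$ and $\phi$ extend in $C^0\cap W^{1,p}_{loc}$. The Hawking
mass is bounded along the outgoing light rays which reach this part of the
horizon.
\end{theorem}

Since the data in Theorem \ref{the:scc} form an open set, the case $p=2$
disproves Christodoulou's formulation for the spherically symmetric system
\eqref{eq:EMS} with $\Lambda>0$. Note that such data abound: in the time
symmetric case the constraints reduce to an ordinary differential equation
for $r$, and a small compactly supported $\phi$ can be prescribed freely.

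\begin{remark}[Sharpness]
By \cite{Hin} there is a quasinormal frequency with $\sigma/\kappa_-\to-i$.
Hence Theorem \ref{the:gap} is sharp and $\beta\to1$, as predicted in
\cite{CCDHJ}. Together with \cite{HV}, it gives regularity $H^s$ for any
prescribed $s<\frac32$ for smooth linear waves close enough to extremality.
The high energy estimates needed here hold in a strip whose width is set by
the photon sphere \cite{Dya} and does not shrink in the limit.
\end{remark}

\begin{remark}[The method]\label{rem:method}
Our weighted estimate may be compared with the proof of the resolvent estimate of D'Ancona and Zhang
\cite[Theorem 3.3]{DZ}. They reduce a radial equation to
$U''+(\sigma^2-V)U=0$, remove the outgoing phase by setting
$U=e^{i\sigma y}v$, and multiply by $w\overline{v'}$, with $w$ an
exponential weight matched to a Hardy inequality. This gives
\begin{equation}\label{eq:DZ}
  \bigl(w(|v'|^2-V|v|^2)\bigr)'=(w'+4w\Im\sigma)|v'|^2-(wV)'|v|^2 .
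\end{equation}
In \cite{DZ} one has $\Im\sigma>0$, but the first coefficient remains
nonnegative for $\Im\sigma=-\gamma<0$ if $w$ grows like $e^{4\gamma y}$. At
the event horizon $V\sim e^{-2\kappa_+y}$, so the second term has the good
sign only for $\gamma\le\kappa_+/2$. This is the threshold of the red-shift
estimate \cite{DR}, and it falls just short of $\kappa_-/2$. We apply an exponential
weight to a quotient of the type $v'/v$ instead, and we allow a variable
phase. This doubles the range of $\gamma$ (Lemma \ref{lem:cone}). A weight
of the same form, read in physical space, is the barrier which controls the
nonlinear problem (Lemma \ref{lem:barrier}).
\end{remark}

\begin{remark}[What is not proved]
Theorem \ref{the:scc} is confined to spherical symmetry. The restriction
$r_c<e^{\pi/2}r_+$ comes from a maximum principle and is probably not
necessary. We make no claim on $C^2$ extensions, or on rough data, for which
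linear waves generically fail to be $H^1$ at the Cauchy horizon \cite{DSR}.
\end{remark}

The paper is organized as follows. In Section \ref{sec:red} we separate
variables and prove the basic weighted estimate. Theorem \ref{the:gap} is
proved in Section \ref{sec:gap}. Section \ref{sec:boot} gives the nonlinear
decay outside the black hole, and in Section \ref{sec:int} we propagate it to
the Cauchy horizon and prove Theorem \ref{the:scc}.

\section{Reduction to a one dimensional problem and weighted estimates}
\label{sec:red}

We fix $r_+,r_c,\epsilon$ and assume that $h=r_+-r_-$ is small. In this
section and the next, implicit constants depend only on $r_+,r_c,\epsilon$.
The factorization
\begin{equation}\label{eq:fact}
  F=\frac{\Lambda}{3r^2}(r-r_-)(r-r_+)(r_c-r)(r+r_-+r_++r_c),
\end{equation}
in which $\Lambda\simeq1$, shows that $\kappa_\pm\simeq h$ and
$\kappa_c\simeq1$. The function $P=F/r^2$ satisfies
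\begin{equation}\label{eq:logP}
  \frac{d}{dx}\log P=-\frac{2}{r^3}(r^2-3Mr+2Q^2)
  =\frac{2}{r^3}(r-r_m)(r_p-r),
\end{equation}
where $r_-<r_m<r_+<r_p<r_c$ by Rolle's theorem. The same theorem at $h=0$
shows that $r_p$ stays away from $r_+$ and $r_c$. Evaluating \eqref{eq:logP}
at $r_+$ we get $r_+-r_m\simeq\kappa_+$.

We choose $x=0$ at $r_p$ and split the line into the \emph{inner side}
$x\le0$ and the \emph{outer side} $x\ge0$. On each side we use the variable
$y=|x|$, and a prime denotes $d/dy$. We write $r_H,\kappa_H$ for the radius
and surface gravity of the horizon at $y=\infty$, and set
\begin{equation*}
  \rho=|r-r_H|,\qquad \Theta=\kappa_H+\rho .
\end{equation*}
The function $\Theta$ is decreasing, and $1/\Theta$ is the length on which
the coefficients vary.

\begin{lemma}\label{lem:coef}
On each side we have $\Theta\lesssim1$, $\Theta\simeq1$ for $y\le1$, and
\begin{gather}
  -\Theta'=F\simeq P\simeq\rho\Theta,\qquad \rho\lesssim 1/y,
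  \label{eq:c1}\\
  -P'\simeq P\Theta\min(y,1),\qquad |P''|\lesssim P\Theta^2,
  \qquad |r''|\lesssim P\Theta,\label{eq:c2}\\
  \int_y^\infty F(s)\,e^{(2-\epsilon)\kappa_+(s-y)}ds
  \le\frac2\epsilon\rho(y).\label{eq:c3}
\end{gather}
\end{lemma}

\begin{proof}
On both sides $r-r_-\simeq r-r_m\simeq\Theta$, so that $F\simeq\rho\Theta$ by
\eqref{eq:fact}. Then $-\rho'\gtrsim\rho^2$, whence $\rho\lesssim1/y$. Since
$|r-r_p|\simeq\min(y,1)$, the first estimate in \eqref{eq:c2} follows from
\eqref{eq:logP}. The other two follow from $|(\log P)''|\lesssim F$ and
$r''=F\,dF/dr$.

We claim that $F/\rho\ge2\kappa_+$. Indeed, on the inner side $F/\rho$ equals
$2\kappa_+$ at $r_+$, and by \eqref{eq:fact} it is increasing in $r$ on a
neighbourhood of $r_+$ independent of $h$. Everywhere else
$F/\rho\gtrsim1$. Thus
$(\rho e^{(2-\epsilon)\kappa_+y})'\le-\frac\epsilon2Fe^{(2-\epsilon)\kappa_+y}$,
and \eqref{eq:c3} follows by integration.
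\end{proof}

Let $\sigma$ be a quasinormal frequency. Projecting on a spherical harmonic
of degree $\ell$, we obtain a nonzero solution on the line of
\begin{equation}\label{eq:mode}
  (r^2\psi')'+r^2(\sigma^2-W)\psi=0,\qquad W=LP,\quad L=\ell(\ell+1).
\end{equation}
On each side $\psi=e^{i\sigma y}f$, where $f$ is smooth at $\rho=0$ and
\begin{equation}\label{eq:frob}
  \partial_\rho(r^2F\partial_\rho f)-2i\sigma r\,\partial_\rho(rf)-Lf=0 .
\end{equation}
The Frobenius exponents at $\rho=0$ are $0$ and $i\sigma/\kappa_H$. If
$\Im\sigma>-\kappa_+$, the second has real part less than $1$. Hence $f$ is
holomorphic near $\rho=0$, it does not vanish there, and
\begin{equation}\label{eq:out}
  \psi'/\psi=i\sigma+O(e^{-2\kappa_Hy})\qquad\text{as }y\to\infty,
\end{equation}
with a constant which may depend on all the parameters.

The following lemma is our basic weighted estimate. One should think of $a$ and $b$
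as the outgoing and incoming parts of the solution.

\begin{lemma}\label{lem:cone}
Let $(a,b)$ solve on $[y_1,\infty)$ the system
\begin{equation*}
  a'=ika+B_{11}a+B_{12}b,\qquad b'=-ikb+B_{21}a+B_{22}b,
\end{equation*}
with continuous coefficients such that $\Im k\le0$ and $|B_{ij}|\le q(y)$. Set
\begin{equation*}
  w(y)=\exp\Bigl(2\int_{y_1}^y|\Im k|\Bigr),\qquad
  R=4\int_{y_1}^\infty qw\,dy .
\end{equation*}
Assume that $R<1$, that $a\neq0$ for large $y$, and that $wb/a\to0$ as
$y\to\infty$. Then $a(y_1)\ne0$ and $|b(y_1)|\le R|a(y_1)|$.
\end{lemma}

\begin{proof}
The quotient $\nu=b/a$ satisfies
\begin{equation*}
  \nu'=-2ik\nu+B_{21}+(B_{22}-B_{11})\nu-B_{12}\nu^2 .
\end{equation*}
Multiply by $w^2\overline\nu$ and take the real part. The derivative of the
weight cancels the contribution of $-2ik\nu$, and we get
$(w|\nu|)'\ge-qw(1+|\nu|)^2$ almost everywhere. On the largest half line
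where $a\ne0$ and $|\nu|<1$, integration from infinity gives
$|\nu|\le w|\nu|\le R<1$. Since $a$ and $b$ cannot vanish together, this half
line is $[y_1,\infty)$.
\end{proof}

\section{The spectral gap for the linear equation}\label{sec:gap}

Equation \eqref{eq:mode} implies
\begin{equation}\label{eq:flux}
  (r^2\overline\psi\psi')'=r^2|\psi'|^2+r^2(W-\sigma^2)|\psi|^2 .
\end{equation}
If $\Im\sigma>0$, then $\psi$ decays exponentially and integration on the
line gives $\sigma^2>0$, which is absurd. Using also the symmetry
$\sigma\mapsto-\overline\sigma$, we may assume from now on that
\begin{equation}\label{eq:strip}
  \sigma=\omega-i\gamma,\qquad \omega\ge0,\qquad
  0\le\gamma\le(1-\epsilon)\kappa_+ .
\end{equation}

\begin{proposition}\label{pro:zero}
If $h$ is small and $\ell=0$, then $\sigma=0$.
\end{proposition}

\begin{proof}
Assume $\sigma\ne0$. On each side, the functions
$a=r(\psi+\psi'/(i\sigma))$ and $b=r(\psi-\psi'/(i\sigma))$ satisfy
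\begin{equation*}
  a'=i\sigma a+\frac{r'}{r}b,\qquad b'=-i\sigma b+\frac{r'}{r}a .
\end{equation*}
By \eqref{eq:out} and \eqref{eq:c3} we can apply Lemma \ref{lem:cone}, with
$R\lesssim\rho(y_1)\lesssim1/y_1$. We fix $y_1$, independent of $h$ and
$\sigma$, such that $|b|\le\frac12|a|$ at $y_1$. Setting $N=|a|^2+|b|^2$, we have
\begin{equation*}
  |N'|\lesssim N,\qquad (|a|^2-|b|^2)'=2\gamma N,
\end{equation*}
uniformly in $\omega$. Therefore at $y=0$
\begin{equation*}
  |a|^2-|b|^2\ge(\tfrac35-C\gamma)N(y_1)>0
\end{equation*}
for small $h$. This cannot hold on both sides, since $a$ and $b$ are exchanged
when we pass from one side to the other.
\end{proof}

For $\ell\ge1$ we argue by contradiction. We consider a sequence of parameters
with $h\to0$, and solutions with $\ell\ge1$ and $\sigma$ as in
\eqref{eq:strip}. The index of the sequence is omitted, and limits are taken
along it. Given $\vartheta\in(0,\pi/2)$, we call a side
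\emph{$\vartheta$-absorbing} if, for all large indices, it contains a point
$y_0\ge0$ such that
\begin{equation}\label{eq:abs}
  \Im(e^{-i\vartheta}\overline\psi\psi')(y_0)>0,\qquad
  \Im\bigl(e^{-i\vartheta}(W-\sigma^2)\bigr)\le0\ \text{ on }(0,y_0).
\end{equation}
The two sides cannot both be $\vartheta$-absorbing. Indeed, by
\eqref{eq:flux} the function $\Im(e^{-i\vartheta}r^2\overline\psi\psi')$ is
nonincreasing on $[0,y_0]$, hence it is positive at $y=0$; but its values at
$y=0$ on the two sides are opposite.

We treat low and high frequencies separately. The next lemma rests on the near
horizon limit, which is also the basis of \cite{Hin}.

\begin{lemma}\label{lem:low}
Assume that $\omega/\kappa_H$ is bounded on one side. Then, along a
subsequence, this side is $\vartheta$-absorbing for all small $\vartheta>0$.
\end{lemma}

\begin{proof}
We may assume that $\sigma/\kappa_H\to\tilde\sigma$, and that $L$ is constant
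or tends to infinity. The number $c=1-i\tilde\sigma$ has real part at least
$\epsilon$. We normalize $f=1$ at $\rho=0$. In each case below, the
coefficients of \eqref{eq:frob}, after rescaling, are holomorphic and converge.
The Frobenius series of $f$ then converges uniformly near the origin, since
$\Re c>0$. By continuous dependence, $f$ converges locally in $C^1$ to the
regular solution of the limit equation. Recall that
$\psi'/\psi=i\sigma-F\partial_\rho f/f$.

\emph{Case 1: $L\to\infty$.} Set $\rho=2\kappa_Hr_H^2z/L$. The limit equation
is $zf_{zz}+cf_z=f$, so the limit of $f$ is ${}_0F_1(;c;z)$, and
\begin{equation*}
  \frac{\psi'}{\kappa_H\psi}\to i\tilde\sigma-2z\frac{f_z}{f},\qquad
  \frac{W}{\kappa_H^2}\to4z .
\end{equation*}
By the asymptotics of modified Bessel functions, $f_z/f\sim z^{-1/2}$ as
$z\to+\infty$. Given $\vartheta$, we fix $z$ so large that at the
corresponding point $y_0$ the argument of $\psi'/\psi$ is within $\vartheta/2$
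of $\pi$, and $W\sin\vartheta\ge|\sigma|^2$. Since $W$ is decreasing,
\eqref{eq:abs} holds.

\emph{Case 2: $L$ constant, inner side.} Set $\rho=hz$, and define $\mu>1$ by
$\mu(\mu-1)=\lim Lh/(2\kappa_+r_+^2)$. The limit equation is
\begin{equation*}
  z(1+z)f_{zz}+(c+2z)f_z=\mu(\mu-1)f .
\end{equation*}
Its regular solution ${}_2F_1(\mu,1-\mu;c;-z)$ behaves as $z\to+\infty$ like
\begin{equation*}
  \frac{\Gamma(c)\Gamma(2\mu-1)}{\Gamma(\mu)\Gamma(c+\mu-1)}\,z^{\mu-1}.
\end{equation*}
The coefficient is not zero, so $zf_z/f\to\mu-1>0$. Since
\begin{equation*}
  \frac{\psi'}{\kappa_+\psi}\to i\tilde\sigma-2z(1+z)\frac{f_z}{f},\qquad
  \frac{W}{\kappa_+^2}\to4\mu(\mu-1)z(1+z),
\end{equation*}
we conclude as in Case 1.

\emph{Case 3: $L$ constant, outer side.} No rescaling is needed, and $\sigma$
tends to a real number $\omega_0\ge0$. If $\omega_0>0$, the limit solution has
the constant flux $r^2\Im(\overline\psi\psi')=\omega_0r_c^2>0$. If $\omega_0=0$,
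it satisfies $r^2F\partial_\rho f=L\int_0^\rho f$, so that $\psi>0>\psi'$. In
both cases \eqref{eq:abs} holds with $y_0=0$ for small $\vartheta$.
\end{proof}

\begin{lemma}\label{lem:high}
Assume that $\omega/\kappa_H\to\infty$ on one side. Then this side is
$\vartheta$-absorbing for all small $\vartheta>0$.
\end{lemma}

\begin{proof}
Let $E=\Re\sigma^2$, so that $E/\omega^2\to1$. The function $Z=E-W$ is
increasing. Let $y_*$ be the least $y\ge0$ with $Z(y)\ge0$; a star will denote
values at $y_*$.

\emph{Step 1: the length scale.} Define $\lambda$ by
\begin{equation*}
  \lambda^{-1}=Z_*^{1/2}+|W'_*|^{1/3}+(E\Theta_*^2)^{1/4}.
\end{equation*}
By \eqref{eq:c1} we have $\Theta_*^2\lesssim\kappa_H^2+P_*\lesssim\omega^2$.
We claim that
\begin{equation}\label{eq:scale}
  \Theta_*\lesssim\lambda^{-1}\lesssim\omega,\qquad
  \omega\gamma\lambda^2\to0 .
\end{equation}
The first part is clear from \eqref{eq:c2}. If $y_*\le1$, then
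$\lambda^{-2}\gtrsim\omega$ and $\omega\gamma\lambda^2\lesssim\gamma$. If
$y_*\ge1$, then $\lambda^{-3}\gtrsim E\Theta_*$, and since
$\gamma\le\Theta_*$ we get
$\omega\gamma\lambda^2\lesssim(\gamma/\omega)^{1/3}$. This proves
\eqref{eq:scale}.

We set
\begin{equation*}
  y_0=\max(0,y_*-c_0\lambda),\qquad y_1=y_*+A\lambda ,
\end{equation*}
where $A\ge1$ will be chosen later. Since $|\Theta'|\lesssim\Theta^2$ and
$|W'|\lesssim W\Theta$, we can fix $c_0>0$ so small that
$\Theta\simeq\Theta_*$ and $W\simeq W_*$ on $[y_0,y_*]$. Then
$|W''|\lesssim E\Theta_*^2\le\lambda^{-4}$ for $y\ge y_0$, and Taylor's formula gives
\begin{equation}\label{eq:zone}
  |Z|+|r''|+|r'|^2\lesssim A^2\lambda^{-2}\qquad\text{on }[y_0,y_1].
\end{equation}

Suppose $y_0>0$. Then $W_*=E$ and
$|W_*'|\simeq E\Theta_*\min(y_*,1)\gtrsim E\Theta_*^2\lambda$. By the
definition of $\lambda$ this implies $|W'_*|\gtrsim\lambda^{-3}$. Moreover
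$|W'|\simeq|W'_*|$ on $[y_*-c_0\lambda/2,y_*]$, hence
$W-E\gtrsim\lambda^{-2}$ on $[0,y_0]$. Since
\begin{equation*}
  \Im\bigl(e^{-i\vartheta}(W-\sigma^2)\bigr)
  =-(W-E)\sin\vartheta+2\omega\gamma\cos\vartheta,
\end{equation*}
the second condition in \eqref{eq:abs} follows from \eqref{eq:scale}, for every
fixed $\vartheta$.

\emph{Step 2: the solution is outgoing at $y_1$.} For $y\ge y_1$ let $k$ be the
principal square root of $\sigma^2-W$. Then
\begin{equation}\label{eq:k}
  \Re k\ge Z^{1/2},\qquad 0\le-\Im k\le\omega\gamma Z^{-1/2}.
\end{equation}
The function $U=r\psi$ solves $U''+(k^2-r''/r)U=0$. We use the Liouville--Green
substitution \cite{Olv}
\begin{equation*}
  U=k^{-1/2}(a+b),\qquad U'+\frac{k'}{2k}U=ik^{1/2}(a-b),
\end{equation*}
which gives
\begin{equation*}
  a'=ika+\frac{\mathcal E}{2ik}(a+b),\quad
  b'=-ikb-\frac{\mathcal E}{2ik}(a+b),\quad
  \mathcal E=\frac{r''}{r}+\frac{k''}{2k}-\frac{3k'^2}{4k^2}.
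\end{equation*}
By \eqref{eq:out} we have $b/a=O(e^{-2\kappa_Hy})$, while the weight $w$ of Lemma
\ref{lem:cone} is $O(e^{2\gamma y})$. Thus it remains to estimate $R$, where
\begin{equation*}
  q=\frac{|\mathcal E|}{2|k|}\lesssim
  Z^{-1/2}\Bigl(P\Theta+\frac{W\Theta^2}{Z}+\frac{W'^2}{Z^2}\Bigr).
\end{equation*}
In this step the implicit constants do not depend on $A$. Let $y_2$ be the least
$y\ge y_*$ such that $W\le\epsilon'E$. By \eqref{eq:strip} and \eqref{eq:k}, we
can fix $\epsilon'=\epsilon'(\epsilon)\in(0,\frac12)$ so that
$2|\Im k|\le(2-\epsilon)\kappa_+$ beyond $y_2$, for large indices.

Consider first $y\in[y_*,y_2]$, if this interval is not a point, and write
$s=y-y_*$. Here $W\simeq E$, so \eqref{eq:c2} gives
$\int_{y_*}^{y_2}\Theta\lesssim1$. Hence $\Theta\simeq\Theta_*$ and
$s\Theta_*\lesssim1$. Distinguishing $y_*\le1$ from $y_*\ge1$ in \eqref{eq:c2},
we find
\begin{equation*}
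  |W'|\simeq|W_*'|+E\Theta_*^2s,\qquad
  Z\simeq Z_*+|W'_*|s+E\Theta_*^2s^2 .
\end{equation*}
For $s\ge\lambda$ it follows that
\begin{equation}\label{eq:near}
  Z\gtrsim\lambda^{-2},\qquad |W'|\lesssim Z/s,\qquad
  W\Theta^2\lesssim Z/s^2,\qquad q\lesssim\lambda/s^2 .
\end{equation}
If $y_*\ge1$, then $Z\gtrsim E\Theta_*s$, and \eqref{eq:k} gives
$\int|\Im k|\lesssim\gamma/\Theta_*\le1$ on $[y_1,y_2]$. If $y_*\le1$, then
$Z\gtrsim Es^2$ and $|\Im k|\lesssim\gamma/s$, with $\gamma\to0$. In both cases
$w\lesssim(s/A\lambda)^{1/2}$ on $[y_1,y_2]$. The contribution of this interval to
$R$ is therefore at most a constant times
\begin{equation*}
  \int_{A\lambda}^\infty\frac{\lambda}{s^2}
  \Bigl(\frac{s}{A\lambda}\Bigr)^{1/2}ds=\frac2A .
\end{equation*}

Consider next $y\ge y_3:=\max(y_1,y_2)$. Here $Z\simeq E$ and
$q\lesssim\omega^{-1}(P\Theta+W\Theta^2/E)$. By \eqref{eq:c1} and \eqref{eq:c3},
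\begin{equation*}
  \int_{y_3}^\infty qw\,dy\lesssim\frac{w(y_3)\Theta(y_3)}{\omega}.
\end{equation*}
If $y_2>y_1$, put $s_2=y_2-y_*$. The right hand side is then
$\lesssim(s_2/A\lambda)^{1/2}\lambda/s_2\le1/A$. If $y_2\le y_1$, it is
\begin{equation}\label{eq:far}
  \frac{\Theta(y_1)}{\omega}\lesssim\frac{\kappa_H}{\omega}+\frac{1}{A\lambda\omega}
  \lesssim o(1)+\frac1A .
\end{equation}
Summing up, $R\lesssim1/A+o(1)$.

By \eqref{eq:near} or \eqref{eq:far}, the same bound holds for $|k'/k^2|$ at $y_1$.
In either case $Z(y_1)\gtrsim\lambda^{-2}$. Lemma \ref{lem:cone} now gives
\begin{equation*}
  \frac{U'}{U}(y_1)=ik(y_1)\bigl(1+O(1/A)+o(1)\bigr).
\end{equation*}
We fix $A$ large. Since $\arg k(y_1)\to0$ by \eqref{eq:scale}, and in view of
\eqref{eq:zone}, we obtain
\begin{equation}\label{eq:y1}
  \lambda\Bigl|\frac{U'}{U}(y_1)\Bigr|\lesssim1,\qquad
  \lambda\Im\frac{U'}{U}(y_1)\gtrsim1 .
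\end{equation}

\emph{Step 3: from $y_1$ to $y_0$.} Normalize $U(y_1)=1$. In the variable
$y/\lambda$, the interval $[y_0,y_1]$ has bounded length, and the equation for $U$
has bounded coefficients by \eqref{eq:zone} and \eqref{eq:scale}. Hence
$|U|+\lambda|U'|\lesssim1$ on it. Moreover
$(\Im\overline UU')'=2\omega\gamma|U|^2$, so that $\lambda\Im\overline UU'$ changes
by $O(\omega\gamma\lambda^2)=o(1)$. Since
$r^2\overline\psi\psi'=\overline UU'-(r'/r)|U|^2$, we deduce from \eqref{eq:y1} that
at $y_0$
\begin{equation*}
  \lambda|\overline\psi\psi'|\lesssim1,\qquad \lambda\Im(\overline\psi\psi')\gtrsim1 .
\end{equation*}
This gives the first condition in \eqref{eq:abs} for all small $\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:gap}]
If the statement is false, Proposition \ref{pro:zero} gives a sequence as above with
$\ell\ge1$. Along a subsequence, on each side $\omega/\kappa_H$ is either bounded or
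tends to infinity. By Lemmas \ref{lem:low} and \ref{lem:high}, along a further
subsequence both sides are $\vartheta$-absorbing for the same small $\vartheta$. We
have seen that this is impossible.
\end{proof}

\section{The bootstrap argument}\label{sec:boot}

From now on we assume $r_c<e^{\pi/2}r_+$, and we set
\begin{equation*}
  \gamma=(1-\epsilon)\kappa_+,\qquad r_0=\sqrt{r_+r_c}.
\end{equation*}
The signs $-$ and $+$ on $J,\xi,\eta,X,Y$ below refer to $r\le r_0$ and $r\ge r_0$.
We begin with the construction of a barrier.

\begin{lemma}\label{lem:barrier}
If $h$ is small, there are $r_1\in(r_-,r_+)$, $r_2>r_c$, and smooth positive functions
$\xi_\pm,\eta_\pm$ on $J_-=[r_1,r_0]$, $J_+=[r_0,r_2]$, such that on $J_\pm$
\begin{gather}
  \mp\frac12\frac{d}{dr}(F\eta_\pm)-\gamma\eta_\pm>\frac{\xi_\pm}{r},\label{eq:b1}\\
  \frac12(F\eta_\mp)(r_0)+\Bigl|\int_{r_0}^r\frac{|F|\eta_\pm}{2s}\,ds\Bigr|
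  <\xi_\pm(r).\label{eq:b2}
\end{gather}
\end{lemma}

\begin{proof}
Let $r_H=r_+$ on $J_-$ and $r_H=r_c$ on $J_+$. Put $\theta=|\log(r/r_H)|$ and
$\xi_\pm=\cos\theta$. On both sides, the value of $\theta$ at $r_0$ is
$\theta_0=\frac12\log(r_c/r_+)<\frac\pi4$. Since $\sin\theta_0<\cos\theta_0$, we can
fix $m>1$ such that
\begin{equation}\label{eq:trig}
  m\sin\theta_0+m(\cos\theta-\cos\theta_0)<\cos\theta,\qquad 0\le\theta\le\theta_0 .
\end{equation}
We define $\eta_\pm$ by requiring that the left hand side of \eqref{eq:b1} be equal to
$m\xi_\pm/r$. Since $\gamma<\kappa_H$, this equation has a solution which is analytic
across $r_H$, with value $m/(r_H(\kappa_H-\gamma))>0$ there. Between $r_H$ and $r_0$ it
is given by
\begin{equation*}
  \frac12F\eta_\pm(r)=m\Bigl|\int_{r_H}^r e^{2\gamma|x(r)-x(s)|}\,
  \frac{\xi_\pm(s)}{s}\,ds\Bigr| .
\end{equation*}

We claim that this tends uniformly to $m\sin\theta$ as $h\to0$. Fix a small
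$\rho_0>0$. On the part of the integral where $|s-r_H|\ge\rho_0$, the exponential
tends uniformly to $1$. The remaining part is at most $(1+o(1))C\rho_0$ by
\eqref{eq:c3}, since $dr=F\,dx$. The claim follows on letting $\rho_0\to0$.

Hence the left hand side of \eqref{eq:b2} tends uniformly to that of \eqref{eq:trig}.
For small $h$, both inequalities thus hold for $r_+\le r\le r_c$. By continuity they
hold on a slightly larger interval $[r_1,r_2]$.
\end{proof}

We now fix $h$. In the rest of the paper, constants may depend on all the parameters of
the reference black hole.

A spherically symmetric solution of \eqref{eq:EMS} has the form
$g=-\Omega^2du\,dv+r^2d\omega^2_{\mathbb S^2}$, and its Maxwell field is determined by
constant charges, of total size $\tilde Q$. The equations are (see \cite{CGNS})
\begin{equation}\label{eq:sys}
\begin{split}
  rr_{uv}+r_ur_v&=-\frac{\Omega^2}{4}\Bigl(1-\frac{\tilde Q^2}{r^2}-\Lambda r^2\Bigr),\\
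  (\log\Omega^2)_{uv}&=-2\phi_u\phi_v+\frac{2r_ur_v}{r^2}+\frac{\Omega^2}{2r^2}
     -\frac{\tilde Q^2\Omega^2}{r^4},\\
  r\phi_{uv}&=-r_u\phi_v-r_v\phi_u,
\end{split}
\end{equation}
together with the constraints, which are propagated by \eqref{eq:sys},
\begin{equation}\label{eq:ray}
  (\Omega^{-2}r_u)_u=-r\Omega^{-2}\phi_u^2,\qquad
  (\Omega^{-2}r_v)_v=-r\Omega^{-2}\phi_v^2 .
\end{equation}
The renormalized Hawking mass $\varpi$ is defined by
\begin{equation*}
  \sF:=-4\Omega^{-2}r_ur_v=1-\frac{2\varpi}{r}+\frac{\tilde Q^2}{r^2}-\frac{\Lambda r^2}{3}.
\end{equation*}
We write $\sF_r$ for the derivative of the last expression at fixed $\varpi$. Then
\begin{equation}\label{eq:mass}
  r_{uv}=-\tfrac14\Omega^2\sF_r,\quad
  \varpi_u=-2r^2\Omega^{-2}r_v\phi_u^2,\quad
  \varpi_v=-2r^2\Omega^{-2}r_u\phi_v^2 .
\end{equation}

From each sphere of the timelike hypersurface $r=r_0$ we draw the future ingoing null
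segment up to $r=r_1$, and the future outgoing one up to $r=r_2$. We label these pairs
of segments by a parameter $\tau$, normalized so that on $J_\pm$
\begin{equation*}
  g=-K^2\sF\,d\tau^2\mp2K\,d\tau\,dr+r^2d\omega^2_{\mathbb S^2},\qquad K(\tau,r_0)=1 .
\end{equation*}
The second null direction, and the derivatives of the field, are
\begin{equation*}
  D=K^{-1}\partial_\tau\mp\tfrac12\sF\partial_r,\qquad
  X_\pm=rD\phi,\qquad Y_\pm=\pm r\partial_r\phi .
\end{equation*}
On $J_-$ we can take $v=\tau$; then $\partial_u=r_u\partial_r$, $\partial_v=KD$ and
$\Omega^2=-2Kr_u$. On $J_+$ the roles of $u,v$ are exchanged and $\Omega^2=2Kr_v$.
Equations \eqref{eq:sys}--\eqref{eq:mass} give
\begin{gather}
  \partial_r\log K=\frac{Y_\pm^2}{r},\qquad
  \partial_r\varpi=\frac12\sF Y_\pm^2,\qquad D\varpi=\mp X_\pm^2,\label{eq:e1}\\
  \partial_r(KX_\pm)=\frac{K\sF}{2r}Y_\pm,\qquad
  DY_\pm=\pm\frac12\sF_rY_\pm\mp\frac{X_\pm}{r}.\label{eq:e2}
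\end{gather}
Comparing the null vectors of the two sides, we have at $r=r_0$
\begin{equation}\label{eq:e3}
  X_\pm=\tfrac12\sF Y_\mp,\qquad \partial_\tau\varpi=\tfrac14\sF^2(Y_+^2-Y_-^2).
\end{equation}

\begin{proposition}[Nonlinear decay]\label{pro:ext}
Consider smooth characteristic data on the two segments $\tau=0$, with
\begin{equation}\label{eq:small}
  |\varpi(0,r_0)-M|+|\tilde Q^2-Q^2|+\sup|Y_\pm(0,\cdot)|\le\delta .
\end{equation}
If $\delta$ is small, the solution exists for all $\tau\ge0$, $r_1\le r\le r_2$.
Moreover, for some $M_\infty=M+O(\delta)$,
\begin{equation}\label{eq:decay}
  |X_\pm|+|Y_\pm|\lesssim\delta e^{-\gamma\tau},\qquad
  |K-1|+|\varpi-M_\infty|+|\partial_\tau\varpi|\lesssim\delta^2e^{-2\gamma\tau}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\delta_1=2\delta/\min\eta_\pm$ and $\Psi_\pm=\delta_1e^{-\gamma\tau}\eta_\pm$, so
that $|Y_\pm|<\Psi_\pm$ at $\tau=0$. Assume that the solution exists on $[0,T]$ and that
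$|Y_\pm|\le\Psi_\pm$ there. By \eqref{eq:e1} and \eqref{eq:e3},
\begin{equation*}
  |K-1|\lesssim\delta^2e^{-2\gamma\tau},\qquad |\varpi-M|\lesssim\delta,
\end{equation*}
uniformly in $T$. Thus $K,\sF,\sF_r$ differ by $O(\delta)$ from $1,F,dF/dr$. In particular
$\sF>0$ at $r_0$ and $\sF<0$ at $r_1,r_2$. It follows that the integral curves of $D$,
followed backwards, remain in $J_\pm$.

We integrate the first equation in \eqref{eq:e2} from $r_0$ and use \eqref{eq:e3}. Since
\eqref{eq:b2} is a strict inequality on a compact set, for small $\delta$ we get
\begin{equation*}
  |X_\pm|\le\delta_1e^{-\gamma\tau}\xi_\pm .
\end{equation*}
Suppose that $|Y_\pm|=\Psi_\pm$ at some point with $0<\tau\le T$. Then
$D(\Psi_\pm-|Y_\pm|)\le0$ at that point, because the function is nonnegative on the backward
integral curve. On the other hand, \eqref{eq:e2} gives there
\begin{equation*}
  D(\Psi_\pm-|Y_\pm|)\ge\delta_1e^{-\gamma\tau}
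  \Bigl(-\frac{\gamma\eta_\pm}{K}
  \mp\frac12\Bigl(\sF\frac{d\eta_\pm}{dr}+\sF_r\eta_\pm\Bigr)-\frac{\xi_\pm}{r}\Bigr),
\end{equation*}
which is positive for small $\delta$ by \eqref{eq:b1}. Hence $|Y_\pm|<\Psi_\pm$ as long as
the solution exists.

These bounds allow us to continue the solution. Indeed, on $J_-$ we have
$\partial_v\log|r_u|=\frac12K\sF_r$ by \eqref{eq:mass}, and similarly on $J_+$. So on bounded
intervals of $\tau$ the coordinates $(\tau,r)$ do not degenerate, and $r,\log\Omega^2,\phi$
and the first null derivatives of $r,\phi$ remain bounded. The second equation in
\eqref{eq:sys} then bounds the first derivatives of $\log\Omega^2$. The standard local theory
for the semilinear system \eqref{eq:sys} now gives existence for all $\tau\ge0$.

Finally, \eqref{eq:e1} gives $|\partial_\tau\varpi|+|\partial_r\varpi|\lesssim\delta^2e^{-2\gamma\tau}$,
and \eqref{eq:decay} follows.
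\end{proof}

\section{The Einstein equations near the Cauchy horizon}\label{sec:int}

It remains to solve \eqref{eq:sys} to the future of the spacelike hypersurface
$\Gamma=\{r=r_1\}$. The mechanism is that of \cite{Daf03}, \cite{CGNS}; we give a direct
argument for small data.

We choose null coordinates such that $v=-u=\int_0^\tau K(\tau',r_1)d\tau'$ on $\Gamma$. Then
$v-\tau$ is bounded, the future domain of dependence of $\Gamma$ corresponds to
\begin{equation*}
  \mathcal D=\{u\le0,\ u+v\ge0\},
\end{equation*}
and on $\Gamma$ we have
\begin{equation}\label{eq:onG}
  r_u=r_v=\tfrac12\sF,\qquad \Omega^2=-\sF .
\end{equation}
Let $\bar F$ be the function in \eqref{eq:RNdS} with mass $M_\infty$ and charge $\tilde Q$,
and let $\bar\kappa=\kappa_-+O(\delta)$ be the surface gravity of its Cauchy horizon. The
corresponding solution of \eqref{eq:sys} depends only on $s=u+v$:
\begin{equation*}
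  \frac{d\bar r}{ds}=\tfrac12\bar F(\bar r),\qquad \bar r(0)=r_1,\qquad
  \bar\Omega^2=-\bar F(\bar r),\qquad\bar\phi=\phi_\infty .
\end{equation*}
Here $\phi_\infty$ is the limit of $\phi$ along $\Gamma$. Note that
$\bar\Omega^2\simeq|\bar r_u|=|\bar r_v|\simeq e^{-\bar\kappa s}$ for $s\ge0$. We set
\begin{equation*}
  \Phi=\bigl(r-\bar r,\ \log(\Omega^2/\bar\Omega^2),\ \phi-\phi_\infty\bigr).
\end{equation*}

\begin{proposition}\label{pro:int}
Assume $\gamma<\kappa_-$. If $\delta$ is small, the solution of Proposition \ref{pro:ext}
exists on $\mathcal D$, and
\begin{equation}\label{eq:int}
  |\Phi_v|\lesssim\delta e^{-\gamma v},\qquad |\Phi|+|\Phi_u|\lesssim\delta e^{\gamma u}.
\end{equation}
\end{proposition}

\begin{proof}
We first check \eqref{eq:int} on $\Gamma$. By \eqref{eq:decay} and \eqref{eq:onG}, only the
derivatives of $\log\Omega^2$ need attention. The vector $\partial_v-\partial_u$ is tangent to
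$\Gamma$. Hence, by \eqref{eq:onG}, \eqref{eq:mass} and \eqref{eq:decay},
\begin{equation*}
  r_{vv}=r_{uv}+(\partial_v-\partial_u)r_v=\tfrac14\sF\sF_r+O(\delta^2e^{-2\gamma v}).
\end{equation*}
Then \eqref{eq:ray} gives
\begin{equation*}
  (\log\Omega^2)_v=\frac{r_{vv}+r\phi_v^2}{r_v}
  =(\log\bar\Omega^2)_v+O(\delta^2e^{-2\gamma v}),
\end{equation*}
and the $u$ derivative is treated in the same way.

The derivatives of $\log\Omega^2$ do not occur in \eqref{eq:sys} except in the principal part.
Subtracting the equations for the two solutions, we therefore get, as long as $\Phi$ is small,
\begin{equation}\label{eq:diff}
  |\Phi_{uv}|\lesssim e^{-\bar\kappa s}(|\Phi|+|\Phi_u|+|\Phi_v|)+|\Phi_u||\Phi_v| .
\end{equation}
Fix $v_1>0$, and let $N(s)$ be the supremum of
$e^{\gamma v}|\Phi_v|+e^{-\gamma u}(|\Phi|+|\Phi_u|)$ on the part of $\mathcal D$ where
$u+v\le s$ and $v\le v_1$. Since $e^{-\gamma v}\le e^{\gamma u}=e^{\gamma s}e^{-\gamma v}$,
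\eqref{eq:diff} implies
\begin{align*}
  e^{\gamma v}|\Phi_{uv}|&\lesssim e^{-(\bar\kappa-\gamma)s}N(s)+e^{\gamma u}N(s)^2,\\
  e^{-\gamma u}|\Phi_{uv}|&\lesssim e^{-\bar\kappa s}N(s)+e^{-\gamma v}N(s)^2,
\end{align*}
and we also have $e^{-\gamma u}|\Phi_v|\le e^{-\gamma s}N(s)$. Starting from $\Gamma$, we
integrate the first inequality in $u$ and the other two in $v$. As $u\le0\le v$, the result is
\begin{equation*}
  N(s)\lesssim\delta+N(s)^2
  +\int_0^s\bigl(e^{-(\bar\kappa-\gamma)s'}+e^{-\gamma s'}\bigr)N(s')\,ds' .
\end{equation*}
The kernel is integrable, since $\gamma<\bar\kappa$ for small $\delta$. Gronwall's lemma and a
continuity argument give $N\lesssim\delta$, uniformly in $s$ and $v_1$. This bound also allows
us to continue the solution to all of $\mathcal D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:scc}]
Take $\epsilon=1/(2p)$. Let $h$ be so small that Lemma \ref{lem:barrier} applies and
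\begin{equation}\label{eq:rate}
  1-\frac1p<\frac{\gamma}{\kappa_-}<1 .
\end{equation}
For small $\delta$, \eqref{eq:rate} also holds with $\bar\kappa$ in place of $\kappa_-$.

In the reference spacetime, choose a sphere of radius $r_0$ to the future of $\Sigma$, in the
static region. The causal past of the two null segments issuing from it meets $\Sigma$ in a
compact set. Let $\Sigma_0$ be a compact neighbourhood of this set. By Cauchy stability for
\eqref{eq:sys}, if $\delta_0$ is small, the development of the perturbed data contains two null
segments on which \eqref{eq:small} holds. By uniqueness and maximality, it then contains the
regions of Propositions \ref{pro:ext} and \ref{pro:int}.

Set $V=-e^{-\bar\kappa v}$. Then
$g=-\hat\Omega^2du\,dV+r^2d\omega^2_{\mathbb S^2}$, where
\begin{equation*}
  \log\hat\Omega^2=\log\bigl(\bar\kappa^{-1}e^{\bar\kappa v}\bar\Omega^2\bigr)
  +\log(\Omega^2/\bar\Omega^2).
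\end{equation*}
The first term and $\bar r$ are smooth functions of $(u,V)$ across $V=0$, since these are
Kruskal coordinates for the exact solution. By \eqref{eq:int},
\begin{equation*}
  |\partial_u\Phi|\lesssim\delta,\qquad
  |\partial_V\Phi|\lesssim\delta|V|^{\frac{\gamma}{\bar\kappa}-1}.
\end{equation*}
Hence $\Phi$ is continuous up to $V=0$, and by \eqref{eq:rate} its first derivatives are in
$L^p$ up to $V=0$, locally in $u$. We put $\Phi(u,V)=\Phi(u,0)$ for small $V>0$. This extends
$g$ and $\phi$ in $C^0\cap W^{1,p}_{loc}$, with $g$ Lorentzian.

The extension is proper, because no sequence with $u$ bounded and $V\to0$ converges in the
development. If one did, the whole curve $\{r=r_0,\ \tau\ge0\}$ of the quotient would lie in the
past of a single point. This curve has infinite proper time, which contradicts global
hyperbolicity.

Finally, $2\gamma>\bar\kappa$ since $p\ge2$. For fixed $u$, \eqref{eq:ray} and \eqref{eq:int}
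give $|(\Omega^{-2}r_v)_v|\lesssim e^{(\bar\kappa-2\gamma)v}$, which is integrable. Thus
$\sF=-4r_u\Omega^{-2}r_v$ is bounded as $v\to\infty$, and so is the Hawking mass.
\end{proof}

\end{document}
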